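% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification 1200
\NoBlackBoxes

\define\aff{\operatorname{aff}}
\define\grad{\operatorname{grad}}
\define\sgn{\operatorname{sgn}}

\topmatter
\title Polar degrees and the polyhedral decision problem \endtitle

\abstract Every algebraic computation tree that decides membership in a
convex polyhedron with $N$ faces is shown to have height $\Omega(\log N)$,
even if the tree is randomized with two-sided error. No hypothesis is made
on the polyhedron. The proof counts faces by means of a deletion-restriction
formula for the polar degrees of a complex hypersurface. As an application,
the randomized complexity of testing majorization is $\Theta(n\log n)$.
\endabstract
\endtopmatter

\document

We prove that the cost of deciding whether a point lies in a convex
polyhedron is at least a constant times the logarithm of the number of its
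faces. Yao and Rivest \cite{YR} obtained such a bound in 1980 for algorithms
that test only the signs of affine functions. For algorithms that may also
multiply and divide, bounds of this kind have been proved for polyhedra with
very many faces in comparison with their dimension or their number of facets
\cite{GKV}, \cite{GKMS}, \cite{G}. We remove these restrictions, and we allow
the algorithm to be randomized. If $P$ has $N$ faces, then an algebraic
computation tree that decides $P$ with error $\epsilon<1/2$ has height at
least $(1-2\epsilon)^2(\log_2N)/21$ (Theorem 4.6). The corresponding result
for decision trees of bounded degree is Theorem 4.8.

The proof rests on the {\it polar degrees\/} of a polynomial. By a theorem of
Dimca and Papadima these numbers are Euler characteristics, so they are
additive; they are also degrees of maps, so they are nonnegative and
semicontinuous. The main step (Theorem 3.3) combines these properties to
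bound a weighted count of the flags of affine subspaces along which a
polynomial vanishes at prescribed levels. A randomized algorithm notices each
level of a flag of faces only with some probability, and the weights account
for the levels that it misses.

Several ingredients come from earlier work on lower bounds. Inputs
infinitesimally close to a flag, and the leading monomials that govern them,
are used in \cite{GKMS} and \cite{G}, and the latter paper also uses the
degree of a gradient map. The description of a computation by quadratic
equations is Ben-Or's \cite{B}. The additivity of the Euler characteristic
was applied to algebraic trees by Yao \cite{Y1}.

\heading 1. The polyhedral decision problem \endheading

A {\it polyhedron\/} is a nonempty intersection $P$ of finitely many closed
half-spaces of $\Bbb R^n$. We write $f_k$ for the number of its
$k$-dimensional faces, and $N=\sum_{k\geq0}f_k$. Logarithms are to base 2.

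\definition{1.1 Definition} An {\it algebraic computation tree\/} with inputs
$x_1,\dots,x_n$ is a finite rooted tree whose leaves are labelled ``accept''
or ``reject'' and whose other nodes are of two kinds. An {\it operation\/}
node has one child and computes $ab$ or $a/b$. A {\it test\/} node has three
children and branches on the sign of $a$. Here $a$ and $b$ are real affine
combinations of the inputs and of the values computed earlier on the path.
No real input may lead to a division by zero.

A {\it decision tree of degree $d$\/} has no operation nodes, and each test
node branches on the sign of a polynomial of degree at most $d$ in the
inputs. In either model the {\it height\/} is the largest number of nonleaf
nodes on a path from the root to a leaf. \enddefinition

Additions and multiplications by constants are free in this definition, so
our bounds also hold when every arithmetic operation is counted, as in
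\cite{B}.

A {\it randomized tree of height $T$\/} is a random variable whose values are
trees of height at most $T$, such that the acceptance of each fixed input is
a measurable event. It {\it decides $P$ with error $\epsilon$\/} if, for
every $x\in\Bbb R^n$, it answers the question ``$x\in P$?'' incorrectly with
probability at most $\epsilon$. A deterministic tree that decides $P$ is an
example with $\epsilon=0$.

The starting point of the subject is the following result \cite{YR}.

\proclaim{1.2 Theorem} If a deterministic decision tree of degree $1$ decides
$P$, then its height is $\Omega(\log f_k)$ for every $k$ with $f_k>0$.
\endproclaim

The standard lower bounds for nonlinear trees are in terms of the number of
components of a set \cite{SY}, \cite{B}, its Euler characteristic \cite{Y1},
or its Betti numbers \cite{Y2}, \cite{GV}. These invariants are trivial for a
convex set. Grigoriev, Karpinski and Vorobjov \cite{GKV} introduced a
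different method for polyhedra. They proved the bound $\Omega(\log N)$ for
deterministic decision trees of degree $d$, provided that
$N>(nd)^{\Omega(n)}$, and the bound $\Omega(\log N/\log\log N)$ for
deterministic computation trees, provided that $N>n^{\Omega(n)}$.

Randomized decision trees were treated by Grigoriev, Karpinski, Meyer auf der
Heide and Smolensky \cite{GKMS}, and randomized computation trees by
Grigoriev \cite{G}. Grigoriev's bound is $\Omega(n\log m)$, where $m$ is the
number of facets, and it requires $P$ to have $m^{\Omega(n)}$ faces. This
excludes, for instance, the permutohedron, which has $2^n-2$ facets and at
most $n^n$ faces. To our knowledge it has remained open whether (1.2) extends
to computation trees for all polyhedra, even in the deterministic case.

\heading 2. Polar degrees \endheading

Let $L$ be a complex affine space of dimension $n$, let $F$ be a nonzero
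polynomial on $L$, and let $U_F=\{F\neq0\}$. For $0\leq k\leq n$ consider
pairs $B\subset A$, where $A\subset L$ is an affine subspace of dimension $k$
and $B$ is a hyperplane of $A$. (If $k=0$ then $B$ is empty.) By generic
topological triviality \cite{V}, the Euler characteristic of
$U_F\cap(A\setminus B)$ is constant on a dense Zariski open set of such
pairs.

\definition{2.1 Definition} The $k$th {\it polar degree\/} of $F$ is
$$\mu_k(F)=(-1)^k\chi\bigl(U_F\cap(A\setminus B)\bigr)$$
for a general pair $B\subset A$ with $\dim A=k$. The {\it total polar
degree\/} is $\mu(F)=\sum_{k=0}^n\mu_k(F)$. \enddefinition

Thus $\mu_0(F)=1$. These numbers were studied by Huh \cite{H}. If $h$ is a
nonconstant form on $\Bbb C^{k+1}$, let $D(h)=\{h\neq0\}\subset\Bbb P^k$, and
let $\grad h:D(h)\to\Bbb P^k$ be the map given by the partial derivatives of
$h$. Its degree is the number of preimages of a general point, which is zero
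if the map is not dominant. We use the following theorem of Dimca and
Papadima \cite{DP, Theorem 1}.

\proclaim{2.2 Theorem} For every nonconstant form $h$ on $\Bbb C^{k+1}$,
$k\geq1$, and a general hyperplane $H\subset\Bbb P^k$,
$$\deg\grad h=(-1)^k\chi(D(h)\setminus H).\qed$$ \endproclaim

Choose an integer $e>\deg F$ and homogenize $F$ to a form $h$ of degree $e$
on $\Bbb C^{n+1}$. Then $h$ vanishes at infinity, so $D(h)=U_F$. If $\hat
A\subset\Bbb C^{n+1}$ is the cone over a general $A$ of dimension $k\geq1$,
then (2.2) gives
$$\mu_k(F)=\deg\grad(h|\hat A).\tag{2.3}$$
In particular $\mu_k(F)\geq0$ and $\mu(F)\geq1$.

\proclaim{2.4 Proposition} Let $H=\{u=0\}$ be an affine hyperplane of $L$,
and write $F=u^aE$, where $E|H\neq0$.

$(1)$ If $a>0$, then $\mu(F)=\mu(E)+\mu(E|H)$.

$(2)$ For every $a\geq0$, $\mu(E|H)\leq\mu(F)$.
\endproclaim

\demo{Proof} If $a>0$, then $U_E$ is the disjoint union of $U_F$ and
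$U_{E|H}$. A general pair $B\subset A$ in $L$ with $\dim A=k\geq1$ meets $H$
in a general pair with $\dim(A\cap H)=k-1$. The Euler characteristic of
complex varieties is additive, so
$$\mu_k(F)=\mu_k(E)+\mu_{k-1}(E|H).$$
Summing over $k$, and using $\mu_0(F)=\mu_0(E)$, we get (1). This also proves
(2) when $a>0$.

Suppose $a=0$. It is enough to show that $\mu_k(F|H)\leq\mu_k(F)$ for $1\leq
k\leq n-1$. Let $h$ be as above, let $A$ be a general $k$-dimensional
subspace of $H$, and choose a linear isomorphism
$\iota:\Bbb C^{k+1}\to\hat A$. Applying (2.3) in $H$, we find that
$\grad(h\circ\iota)$ has degree $m=\mu_k(F|H)$. If $m>0$, there is a point
$c\in\Bbb P^k$ with $m$ preimages, at each of which this map is a local
isomorphism. By the implicit function theorem, if
$\iota':\Bbb C^{k+1}\to\Bbb C^{n+1}$ is a linear map near $\iota$, then every
point near $c$ has at least $m$ preimages under $\grad(h\circ\iota')$. We may
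take the image of $\iota'$ to be general, and then $m\leq\mu_k(F)$ by
(2.3).\qed\enddemo

\remark{Remark} If $F$ is a product of real affine functions, then $\mu(F)$
is the number of regions of the corresponding arrangement, and (2.4)(1) is
Zaslavsky's recursion \cite{Z}. For us it is essential that $F$ may also have
nonlinear factors. \endremark

Next we bound the total polar degree from above.

\proclaim{2.5 Proposition} Let $F$ be a nonzero polynomial on $\Bbb C^n$.

$(1)$ Suppose that $V\subset\Bbb C^n\times\Bbb C^m$ is defined by equations
of degree at most $2$, and that the first projection is a homeomorphism of
$V$ onto $U_F$. Then $\mu(F)\leq7\cdot9^{n+m}$.

$(2)$ If $F$ is a product of $s$ polynomials of degree at most $d$, where
$d\geq1$, then $\mu(F)\leq2^{s+2}(2d)^{n+1}$.
\endproclaim

\demo{Proof} Milnor \cite{M, Theorem 2} proved that the sum of the Betti
numbers of a subset of $\Bbb R^q$ defined by equations of degree at most $2$
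is at most $2\cdot3^{q-1}$. Let $B=\{\ell=0\}\subset A$. In case (1), adjoin
a variable $w$ and the equation $w\ell=1$. This identifies
$U_F\cap(A\setminus B)$ with a subset of $\Bbb C^{k+m+1}$ defined by
equations of degree at most $2$. Hence $\mu_k(F)\leq6\cdot9^{k+m}$, and (1)
follows by summation.

In case (2) take $e=\deg F+1$ in (2.3). Then $h|\hat A=g_0g_1\cdots g_s$,
where the $g_i$ are forms of degree at most $d$ on $\Bbb C^{k+1}$. The vector
$\sum_i\nabla g_i/g_i$ is homogeneous of degree $-1$, and it is nonzero on
$\{h\neq0\}$ by Euler's identity. So for general $c\in\Bbb C^{k+1}$ the
preimages of $[c]$ under $\grad(h|\hat A)$ correspond bijectively to the
solutions $(x,z)\in\Bbb C^{k+1}\times\Bbb C^{s+1}$ of
$$z_ig_i(x)=1\quad(0\leq i\leq s),\qquad \sum_iz_i\nabla g_i(x)=c.$$
These $k+s+2$ equations have degree at most $d$ in $x$ and at most $1$ in
$z$. By the bihomogeneous B\'ezout bound for isolated solutions \cite{MS},
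$$\mu_k(F)\leq\binom{k+s+2}{k+1}d^{k+1}\leq2^{k+s+2}d^{k+1}.$$
The last bound also holds for $k=0$. Summation gives (2).\qed\enddemo

\heading 3. Flags \endheading

A {\it flag of length $r$\/} in the complex affine space $L$ is a sequence
$\Lambda=(L_0,\dots,L_r)$ in which $L_0=L$ and each $L_j$ is an affine
hyperplane of $L_{j-1}$.

\definition{3.1 Definition} The {\it orders\/} $\nu_1(F),\dots,\nu_r(F)$ of a
nonzero polynomial $F$ along $\Lambda$ are defined as follows. Let
$F^{(0)}=F$. Given $F^{(j-1)}$ on $L_{j-1}$, choose an affine equation $u_j$
of $L_j$ in $L_{j-1}$, and write
$$F^{(j-1)}=u_j^{\nu_j(F)}E,\qquad F^{(j)}=E|L_j\neq0.$$ \enddefinition

The orders do not depend on the choice of the $u_j$. They satisfy
$\nu_j(FG)=\nu_j(F)+\nu_j(G)$, and so they extend to nonzero rational
functions. If the polynomial $F$ does not vanish identically on $L_r$, then
all its orders are zero. In coordinates $u_1,\dots,u_n$ such that
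$L_j=\{u_1=\dots=u_j=0\}$, the orders are the first $r$ entries of the
lexicographically least exponent vector among the monomials of $F$.

\definition{3.2 Definition} Let $\Cal F$ be a finite set of flags of length
$r$ in $L$. A {\it successor\/} of $(L_0,\dots,L_{j-1})$ is a hyperplane $H$
such that some flag in $\Cal F$ begins with $(L_0,\dots,L_{j-1},H)$.

The set $\Cal F$ is {\it ordered\/} if the successors of each initial segment
are given a linear order with the following property. For every
$(L_0,\dots,L_r)\in\Cal F$ and every $j$, no successor of
$(L_0,\dots,L_{j-1})$ that precedes $L_j$ contains $L_r$.

A {\it weighting\/} of $\Cal F$ assigns to the successors of each initial
segment nonnegative numbers with sum at most $1$. For $\Lambda\in\Cal F$ we
denote by $p_j(\Lambda)$ the number assigned to $L_j$ as a successor of
$(L_0,\dots,L_{j-1})$. \enddefinition

The lower bounds will be deduced from the next theorem.

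\proclaim{3.3 Theorem} Let $\Cal F$ be an ordered set of flags of length $r$
in $L$, with a weighting. Let $F$ be a nonzero polynomial on $L$, and let
$J\subset\{1,\dots,r\}$. Let $\Cal F(F,J)$ be the set of flags in $\Cal F$
along which $\nu_j(F)>0$ for all $j\in J$. Then
$$\sum_{\Lambda\in\Cal F(F,J)}\ \prod_{j\notin J}p_j(\Lambda)\leq\mu(F).$$
\endproclaim

\demo{Proof} We use induction on $r$. If $r=0$, the sum is at most $1$, and
$1\leq\mu(F)$. Suppose $r>0$. For each successor $H$ of $(L)$, the flags with
$L_1=H$ give an ordered weighted set of flags of length $r-1$ in $H$. Let
$$S_H=\sum_{\Lambda\in\Cal F(F,J),\ L_1=H}\ \
\prod_{j\geq2,\ j\notin J}p_j(\Lambda).$$

First suppose $1\notin J$. Write $F=u^aE$, where $H=\{u=0\}$ and $E|H\neq0$.
Along a flag with $L_1=H$, the orders $\nu_2(F),\dots,\nu_r(F)$ are the
orders of $E|H$. By induction and (2.4)(2),
$$S_H\leq\mu(E|H)\leq\mu(F).$$
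The sum in the theorem is a linear combination of the $S_H$ whose
coefficients are nonnegative and add up to at most $1$. So it is at most
$\mu(F)$.

Now suppose $1\in J$. Only the successors on which $F$ vanishes contribute.
List them in order as $H_1,\dots,H_m$, with equations $v_1,\dots,v_m$, and
write
$$F=v_1^{a_1}\cdots v_m^{a_m}E,\qquad F_i=v_i^{a_i}\cdots v_m^{a_m}E,
\qquad F_{m+1}=E,$$
where $a_i>0$ and no $v_i$ divides $E$. Consider a flag in $\Cal F$ with
$L_1=H_i$. Since $\Cal F$ is ordered, none of $v_1,\dots,v_{i-1}$ vanishes
identically on $L_r$. Hence $F$ and $F_i$ have the same orders along this
flag, and $\nu_2(F),\dots,\nu_r(F)$ are the orders of $F_{i+1}|H_i$. By
induction and (2.4)(1),
$$S_{H_i}\leq\mu(F_{i+1}|H_i)=\mu(F_i)-\mu(F_{i+1}).$$
The sum in the theorem is $\sum_iS_{H_i}$, which is therefore at most
$\mu(F)-\mu(E)\leq\mu(F)$.\qed\enddemo

The faces of a polyhedron give rise to ordered sets of flags. A {\it chain\/}
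ending at the face $G$ is a sequence $P=G_0\supset G_1\supset\dots\supset
G_r=G$ in which each $G_j$ is a facet of $G_{j-1}$. If $\dim P=n$, the
complexified affine hulls of the $G_j$ form a flag in $\Bbb C^n$.

\proclaim{3.4 Proposition} Let $P\subset\Bbb R^n$ be an $n$-dimensional
polyhedron, suppose $f_k>0$, and let $r=n-k$. One can choose a chain ending
at each $k$-face $G$ so that the resulting flags form an ordered set. This
set has a weighting such that, for the flag of each $G$,
$$0<p_j(G)\leq1,\qquad\prod_{j=1}^rp_j(G)=\frac1{f_k}.$$ \endproclaim

\demo{Proof} Order the facets of each face of $P$ arbitrarily. Given $G$, let
$G_j$ be the first facet of $G_{j-1}$ that contains $G$. An earlier facet
$G'$ of $G_{j-1}$ does not contain $G$. Since $G'=G_{j-1}\cap\aff G'$,
neither does $\aff G'$. Thus the flags form an ordered set.

Let $w_j(G)$ be the number of $k$-faces whose chains begin with
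$G_0,\dots,G_j$, and put $p_j(G)=w_j(G)/w_{j-1}(G)$. This is a weighting, and
the product telescopes from $w_0=f_k$ to $w_r=1$.\qed\enddemo

\heading 4. The lower bound \endheading

We may assume that $P$ has dimension $n$ and has a vertex. For otherwise let
$A$ be an affine subspace of $\aff P$ complementary to the lineality space of
$P$. Then $P\cap A$ has these properties in $A$, and it has as many faces as
$P$. Substituting an affine parametrization of $A$ into a tree increases
neither its height nor, for a decision tree, its degree.

A path from the root of a tree to a leaf is {\it generic\/} if every divisor
along it is a nonzero rational function of the inputs, and if it takes the
zero branch at a test exactly when the tested function is identically zero. A
tree of height at most $T$ has at most $2^T$ generic paths.

Given a generic path $\gamma$, start with the ring $\Bbb C[x_1,\dots,x_n]$
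and invert, in turn, each divisor and each nonzero tested function along
$\gamma$. Each of these belongs to the ring already constructed. The result
is therefore $\Bbb C[x_1,\dots,x_n][1/F_\gamma]$ for a nonzero polynomial
$F_\gamma$. For a decision tree we take $F_\gamma$ to be the product of the
nonzero tested polynomials.

\proclaim{4.1 Lemma} If $\gamma$ is a generic path in a computation tree of
height at most $T$, then $\mu(F_\gamma)\leq7\cdot9^{n+2T}$. \endproclaim

\demo{Proof} Introduce new variables and equations at the nodes of $\gamma$:
the equation $y=ab$ for a product, the equations $zb=1$ and $y=az$ for a
quotient, and the equation $za=1$ for a test of a nonzero function. There are
at most $2T$ new variables, and the equations have degree at most $2$. They
have a solution over $x\in\Bbb C^n$ precisely when $F_\gamma(x)\neq0$. The
solution is then unique and depends continuously on $x$. Now apply
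(2.5)(1).\qed\enddemo

We shall run the tree on inputs close to a chain $P=G_0\supset\dots\supset
G_r=G$. Choose real affine coordinates $u_1,\dots,u_n$, with origin in the
relative interior of $G$, such that
$$\aff G_j=\{u_1=\dots=u_j=0\},\qquad u_j\geq0\ \text{ on }G_{j-1}
\qquad(1\leq j\leq r).$$
For positive $t_1,\dots,t_n$ let $x^0(t)$ be the point with coordinates
$(t_1,\dots,t_n)$. For $1\leq j\leq r$ let $x^j(t)$ be the point obtained
from $x^0(t)$ by changing the sign of the $j$th coordinate.

A statement holds {\it eventually\/} if it holds whenever $t_n$ is
sufficiently small, $t_{n-1}$ is sufficiently small in terms of $t_n$, and so
on down to $t_1$. The eventual sign of a nonzero real polynomial at these
points is that of its lexicographically least term. Consequently a nonzero
real rational function $g$ has an eventual nonzero sign at each $x^j(t)$, and
eventually
$$\sgn g(x^j(t))=(-1)^{\nu_j(g)}\sgn g(x^0(t))\qquad(1\leq j\leq r).
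\tag{4.2}$$

\proclaim{4.3 Lemma} Eventually $x^0(t)\in P$, and $x^j(t)\notin P$ for
$1\leq j\leq r$. \endproclaim

\demo{Proof} Let $y^i=(0,\dots,0,t_{i+1},\dots,t_n)$. Eventually $y^r$ lies
in the relative interior of $G_r$. Suppose that $1\leq i\leq r$ and that
$y^i$ lies in the relative interior of $G_i$. Near $y^i$ the face $G_{i-1}$
coincides with the half-space $u_i\geq0$ of its affine hull. So $y^{i-1}$
lies in the relative interior of $G_{i-1}$ when $t_i$ is small. By descending
induction, eventually $x^0(t)=y^0\in P$.

The point $(0,\dots,0,-t_j,t_{j+1},\dots,t_n)$ lies in $\aff G_{j-1}$ but not
in $G_{j-1}=P\cap\aff G_{j-1}$. Since $P$ is closed, $x^j(t)\notin P$ when
$t_1,\dots,t_{j-1}$ are small enough.\qed\enddemo

Let $\tau$ be a deterministic tree, which need not decide $P$. By induction
from the root, each input $x^j(t)$ eventually follows a fixed generic path
$\gamma^j$. Let $D_\tau(G)$ be the set of $j\in\{1,\dots,r\}$ such that
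$\gamma^j$ and $\gamma^0$ end in different answers.

\proclaim{4.4 Lemma} Let $\tau$ have height at most $T$.

$(1)$ If $j\in D_\tau(G)$, then $\nu_j(F_{\gamma^0})>0$.

$(2)$ The set $D_\tau(G)$ has at most $2T$ elements if $\tau$ is a
computation tree, and at most $dT$ elements if $\tau$ is a decision tree of
degree $d$.
\endproclaim

\demo{Proof} If $j\in D_\tau(G)$, the paths $\gamma^0$ and $\gamma^j$ separate
at a test of some nonzero function $g$, and $\nu_j(g)$ is odd by (4.2). Since
$g$ is a unit of $\Bbb C[x][1/F_{\gamma^0}]$, it is a constant times a
product of integer powers of irreducible factors of $F_{\gamma^0}$. One of
these factors has $\nu_j>0$. This proves (1).

For (2) it suffices to count the indices $j$ such that $\nu_j(g)\neq0$ for
some nonzero function $g$ tested on $\gamma^0$. A polynomial of degree at
most $d$ has at most $d$ nonzero orders, which settles the case of decision
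trees.

In a computation tree each node involves at most two affine functions of the
inputs, together with earlier values. So all the tested functions are
rational functions of linear forms $w_1,\dots,w_q$ in $u_1,\dots,u_n$, with
$q\leq2T$. After row reduction we may assume that the $w_i$ are nonzero and
that the indices $j_i$ are distinct, where $u_{j_i}$ is the last coordinate
occurring in $w_i$. Then $u_{j_i}$ is the least monomial of $w_i$, and
distinct monomials in the $w_i$ have distinct least monomials in the $u_j$.
Hence every nonzero rational function of the $w_i$ has $\nu_j=0$ for
$j\notin\{j_1,\dots,j_q\}$.\qed\enddemo

The following estimate applies to both kinds of trees.

\proclaim{4.5 Proposition} Suppose that a randomized tree $\tau$ of height
$T$ decides $P$ with error $\epsilon<1/2$, and let $\delta=1-2\epsilon$.

$(1)$ For every chain of length $r$ ending at a face $G$, and for $1\leq
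j\leq r$, the probability that $j\in D_\tau(G)$ is at least $\delta$.

$(2)$ If $\mu(F_\gamma)\leq M$ for every generic path $\gamma$ of every value
of $\tau$, then
$$f_k^{\,\delta}\leq2^{T+n}M\qquad(0\leq k\leq n).$$
\endproclaim

\demo{Proof} Fix $j\in\{0,\dots,r\}$. For each value of $\tau$, the set of $t$
such that $\tau$ errs at $x^j(t)$ is semialgebraic. Its indicator function
therefore has a limit as $t_1\downarrow0$, and this limit is again a
semialgebraic indicator function. Continue with $t_2,\dots,t_n$. By (4.3),
the iterated limit is zero precisely when $\gamma^j$ accepts, in the case
$j=0$, or rejects, in the case $j>0$. Applying dominated convergence $n$
times, we see that the iterated limit is measurable and has expectation at
most $\epsilon$. So for $j>0$ the probability that $\gamma^0$ accepts and
$\gamma^j$ rejects is at least $1-2\epsilon$. This proves (1).

For (2), take the chains and the weighting of (3.4), and let $G$ range over
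the $k$-faces. Put
$$X(\tau)=\frac1{f_k}\sum_G\ \sum_{j\in D_\tau(G)}\log\frac1{p_j(G)}.$$
All the terms are nonnegative, and $\sum_{j=1}^r\log(1/p_j(G))=\log f_k$ for
each $G$. By (1), the expectation of $X$ is at least $\delta\log f_k$. Fix a
value of $\tau$ such that $X(\tau)\geq\delta\log f_k$. By (3.4) and the
inequality of arithmetic and geometric means,
$$\sum_G\ \prod_{j\notin D_\tau(G)}p_j(G)
=\frac1{f_k}\sum_G\ \prod_{j\in D_\tau(G)}\frac1{p_j(G)}
\geq2^{X(\tau)}\geq f_k^{\,\delta}.$$
Now group the faces $G$ according to the path $\gamma=\gamma^0$ and the set
$J=D_\tau(G)$. There are at most $2^T\cdot2^r$ groups. By (4.4)(1), the flags
in a group belong to $\Cal F(F_\gamma,J)$. So by (3.3) each group contributes
at most $M$ to the left side.\qed\enddemo

We can now extend (1.2) to randomized computation trees.

\proclaim{4.6 Theorem} Let $P$ be any polyhedron, and let $N$ be the number
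of its faces. If a randomized algebraic computation tree of height $T$
decides $P$ with error $\epsilon<1/2$, then
$$T\geq\frac{(1-2\epsilon)^2}{21}\,\log N.$$
In particular, a deterministic algebraic computation tree that decides $P$
has height at least $(\log N)/21$. \endproclaim

\demo{Proof} Reduce to the case that $P$ has dimension $n$ and has a vertex.
If $n=0$ then $N=1$ and there is nothing to prove, so suppose $n\geq1$. Apply
(4.5)(1) to a chain ending at a vertex $G$. The expected size of $D_\tau(G)$
is at least $\delta n$. By (4.4)(2),
$$n\leq2T/\delta,$$
and in particular $T\geq1$. By (4.5)(2) and (4.1),
$$f_k^{\,\delta}\leq7\cdot18^n\cdot162^T\qquad(0\leq k\leq n).$$
Since $N\leq(n+1)\max_kf_k\leq2^n\max_kf_k$, we obtain
$$\align\log N&\leq n+\delta^{-1}(\log7+n\log18+T\log162)\\
&\leq\delta^{-2}\,T\log(4\cdot7\cdot18^2\cdot162)\\
&\leq21\,\delta^{-2}\,T.\qed\endalign$$\enddemo

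\subhead 4.7 Decision trees of bounded degree\endsubhead A decision tree may
test a polynomial that is expensive to compute, so it is not covered by
(4.6). But only the estimate of $\mu(F_\gamma)$ and the bound for $n$ need to
be changed.

\proclaim{4.8 Theorem} Let $P\subset\Bbb R^n$ be any polyhedron, with $N$
faces. Suppose that a randomized decision tree of degree $d\geq1$ and height
$T$ decides $P$ with error $\epsilon<1/2$, and let $\delta=1-2\epsilon$. Then
$$2T\geq\delta\log N-(n+1)\log8d,\tag{1}$$
$$T\geq\frac{\delta^2}{3d\log8d}\,\log N.\tag{2}$$ \endproclaim

\demo{Proof} The reduction at the beginning of this section does not increase
$n$, so again we may assume that $\dim P=n\geq1$ and that $P$ has a vertex.
By (2.5)(2) we can take $M=2^{T+2}(2d)^{n+1}$ in (4.5). Thus
$f_k^{\,\delta}\leq2\cdot4^T(4d)^{n+1}$. Together with $N\leq2^n\max_kf_k$,
this gives (1).

By (4.5)(1) and (4.4)(2) we have $\delta n\leq dT$, so $n+1\leq2dT/\delta$.
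Since $d\log8d\geq3$, it follows from (1) that
$$\delta\log N\leq2T+2\delta^{-1}Td\log8d\leq3\delta^{-1}Td\log8d.\qed$$
\enddemo

\remark{Remark} For fixed $d$ and $\epsilon$, inequality (2) gives the bound
$\Omega(\log N)$ for all polyhedra. Inequality (1) gives it with a constant
independent of $d$ as soon as $N\geq(8d)^{2(n+1)/\delta}$. Compare the
hypothesis $N>(nd)^{\Omega(n)}$ of \cite{GKV} for deterministic trees.
\endremark

\heading 5. Majorization \endheading

Fix $y\in\Bbb R^n$ with distinct coordinates. The vector $x$ is {\it
majorized\/} by $y$ if $\sum x_i=\sum y_i$ and, for each $k$, the sum of the
$k$ largest coordinates of $x$ is at most the sum of the $k$ largest
coordinates of $y$. By Rado's theorem \cite{R}, the vectors majorized by $y$
form the {\it permutohedron\/} $\Pi(y)$, the convex hull of the $n!$
permutations of $y$.

\proclaim{5.1 Corollary} The least height of a randomized algebraic
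computation tree that decides, with error $1/3$, whether $x$ is majorized by
$y$ is $\Theta(n\log n)$. \endproclaim

\demo{Proof} The permutations of $y$ lie on a sphere, so they are all
vertices of $\Pi(y)$. By (4.6) the height is at least $(\log n!)/189$. For
the upper bound, sort the coordinates of $x$ and then make $n$ linear
tests.\qed\enddemo

For deterministic trees this lower bound also follows from Ben-Or's theorem,
since the intersection of $\Pi(y)$ with its circumscribed sphere has $n!$
components. That reduction cannot give (5.1), because a randomized tree can
recognize the vertex set in $O(n)$ steps: it compares $\prod(s-x_i)$ with
$\prod(s-y_i)$ at a random $s\in\{1,\dots,3n\}$ ({\it cf\.} \cite{BKL}). Thus
randomization speeds up the test for the vertices of the permutohedron by a
factor of order $\log n$, but it speeds up the test for their convex hull by
at most a constant factor. The lower bound in (5.1) applies equally to every
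polytope with $n!$ vertices, whether or not it is inscribed in a sphere.

\remark{Remark} The order of growth in (4.6) is best possible. Let
$P\subset\Bbb R^{2q}$ be a product of $q$ convex $m$-gons, so that
$N=(2m+1)^q$. To test membership in an $m$-gon, locate the first coordinate
of the point among those of the vertices by binary search, and then test the
two relevant edges. Hence a deterministic tree with only linear tests decides
$P$ in height $O(q\log m)=O(\log N)$, for all $q\geq1$ and $m\geq3$.
\endremark

\Refs
\widestnumber\key{GKMS}

\ref\key B\by M. Ben-Or\paper Lower bounds for algebraic computation
trees\inbook Proc. 15th ACM Symposium on Theory of Computing\yr 1983\pages
80--86\endref

\ref\key BKL\by P. B\"urgisser, M. Karpinski and T. Lickteig\paper On
randomized semi-algebraic test complexity\jour J. Complexity\vol 9\yr
1993\pages 231--251\endref

\ref\key DP\by A. Dimca and S. Papadima\paper Hypersurface complements,
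Milnor fibers and higher homotopy groups of arrangements\jour Ann. of Math.
\vol 158\yr 2003\pages 473--507\endref

\ref\key G\by D. Grigoriev\paper Randomized complexity lower bound for
arrangements and polyhedra\jour Discrete Comput. Geom.\vol 21\yr 1999\pages
329--344\endref

\ref\key GKMS\by D. Grigoriev, M. Karpinski, F. Meyer auf der Heide and
R. Smolensky\paper A lower bound for randomized algebraic decision
trees\jour Comput. Complexity\vol 6\yr 1996/97\pages 357--375\endref

\ref\key GKV\by D. Grigoriev, M. Karpinski and N. Vorobjov\paper Lower bound
on testing membership to a polyhedron by algebraic decision and computation
trees\jour Discrete Comput. Geom.\vol 17\yr 1997\pages 191--215\endref

\ref\key GV\by A. Gabrielov and N. Vorobjov\paper On topological lower bounds
for algebraic computation trees\jour Found. Comput. Math.\vol 17\yr
2017\pages 61--72\endref

\ref\key H\by J. Huh\paper Milnor numbers of projective hypersurfaces and the
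chromatic polynomial of graphs\jour J. Amer. Math. Soc.\vol 25\yr 2012\pages
907--927\endref

\ref\key M\by J. Milnor\paper On the Betti numbers of real varieties\jour
Proc. Amer. Math. Soc.\vol 15\yr 1964\pages 275--280\endref

\ref\key MS\by A. Morgan and A. Sommese\paper A homotopy for solving general
polynomial systems that respects $m$-homogeneous structures\jour Appl. Math.
Comput.\vol 24\yr 1987\pages 101--113\endref

\ref\key R\by R. Rado\paper An inequality\jour J. London Math. Soc.\vol 27\yr
1952\pages 1--6\endref

\ref\key SY\by J. M. Steele and A. C. Yao\paper Lower bounds for algebraic
decision trees\jour J. Algorithms\vol 3\yr 1982\pages 1--8\endref

\ref\key V\by J.-L. Verdier\paper Stratifications de Whitney et th\'eor\`eme
de Bertini-Sard\jour Invent. Math.\vol 36\yr 1976\pages 295--312\endref

\ref\key Y1\by A. C. Yao\paper Algebraic decision trees and Euler
characteristics\jour Theoret. Comput. Sci.\vol 141\yr 1995\pages
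133--150\endref

\ref\key Y2\bysame\paper Decision tree complexity and Betti numbers\jour
J. Comput. System Sci.\vol 55\yr 1997\pages 36--43\endref

\ref\key YR\by A. C. Yao and R. L. Rivest\paper On the polyhedral decision
problem\jour SIAM J. Comput.\vol 9\yr 1980\pages 343--347\endref

\ref\key Z\by T. Zaslavsky\book Facing up to arrangements: face-count
formulas for partitions of space by hyperplanes\bookinfo Mem. Amer. Math.
Soc., no. 154\yr 1975\endref

\endRefs

\enddocument
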